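\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GT}{\mathbb{GT}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Dim}{\operatorname{Dim}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\vp}{\varphi}

\begin{document}

\title[Harmonic analysis on $U(\infty)$ for all parameters]{The spectral
decomposition of the generalized regular representations of $U(\infty)$ for
all values of the parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

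\begin{abstract}
Theorem \ref{main} below decomposes Olshanski's representations $T_{z,w}$ of
the infinite-dimensional unitary group into irreducibles for all complex $z$
and $w$. This includes the half-space $\re(z+w)\le-1/2$, where the
distinguished vector does not exist and infinite spectral measures appear. The
spectral measures are computed from scaling limits of Christoffel--Uvarov
deformations of discrete orthogonal polynomial ensembles. We also determine
which of the representations are disjoint.
\end{abstract}

\maketitle

\section{Introduction.}

\subsection{Outline of the main results}

\subsubsection{Generalized regular representations}
The group $U(\infty)=\bigcup_N U(N)$ has no Haar measure, and hence no regular
representation. Olshanski \cite{Ol} introduced a substitute: a family
$T_{z,w}$, $(z,w)\in\C^2$, of unitary representations of
$G=U(\infty)\times U(\infty)$. The \emph{problem of harmonic analysis on
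$U(\infty)$} is to decompose them into irreducibles. We recall the
construction.

The group $G(N)=U(N)\times U(N)$ acts on $L^2(U(N))$ by
$f(U)\mapsto f(g_2^{-1}Ug_1)$. Write
$U=\left(\begin{smallmatrix}U_{11}&U_{12}\\U_{21}&D\end{smallmatrix}\right)$
with a scalar $D$, and put $\operatorname{pr}U=U_{11}-U_{12}(1+D)^{-1}U_{21}$.
If $U$ is Haar distributed, then $\operatorname{pr}U$ is Haar distributed on
$U(N-1)$ and independent of $D$, see \cite{Ne}. Set
$$\Sigma=2\re(z+w),\qquad
\sigma_N=\frac{\Gamma(N)\Gamma(\Sigma+N)}{|\Gamma(z+\bar w+N)|^2}.$$
For $\Sigma+N>0$ the operator
\begin{equation}\label{embed}
(L_Nf)(U)=\sigma_N^{-1/2}(1+D)^z(1+\bar D)^w f(\operatorname{pr}U)
\end{equation}
is an isometry $L^2(U(N-1))\to L^2(U(N))$ that commutes with $G(N-1)$. The
representation $T_{z,w}$ is the inductive limit along these isometries.

\subsubsection{Spherical representations}
Let $\Omega$ be the set of points
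$\om=(\alpha^\pm,\beta^\pm,\delta^\pm)$, where $\alpha^\pm$ and $\beta^\pm$
are non-increasing sequences of non-negative numbers and
$$\beta_1^++\beta_1^-\le1,\qquad
\gamma^\pm:=\delta^\pm-\sum_i(\alpha_i^\pm+\beta_i^\pm)\ge0.$$
It is locally compact in the product topology. The extreme characters of
$U(\infty)$ are the functions $\chi^\om(U)=\det\Phi_\om(U)$, where
$$\Phi_\om(u)=e^{\gamma^+(u-1)+\gamma^-(u^{-1}-1)}\prod_i
\frac{1+\beta_i^+(u-1)}{1-\alpha_i^+(u-1)}\cdot
\frac{1+\beta_i^-(u^{-1}-1)}{1-\alpha_i^-(u^{-1}-1)}.$$
Let $T^\om$ be the irreducible representation of $G$ with a unit vector
$\xi_\om$ whose matrix coefficient is $\chi^\om(g_1g_2^{-1})$. We shall mostly
use the function
$$F_\om(\zeta)=\Phi_\om\Big(1+\frac1\zeta\Big)
=e^{\frac{\gamma^+}{\zeta}-\frac{\gamma^-}{\zeta+1}}\prod_i
\frac{\zeta+\beta_i^+}{\zeta-\alpha_i^+}\cdot
\frac{\zeta+1-\beta_i^-}{\zeta+1+\alpha_i^-}.$$
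Let $X(\om)$ be the configuration of its zeros and poles in
$\R\setminus\{-1,0\}$, counted with multiplicity. The zeros lie in $(-1,0)$,
and the poles lie outside $[-1,0]$.

\subsubsection{Earlier results}
Suppose that $\re(z+w)>-1/2$. Then the functions
$f_N(U)=\det\big((1+U)^z(1+U^*)^w\big)$ are square integrable and define a
distinguished vector of $T_{z,w}$. This vector generates a subrepresentation
$\int^\oplus T^\om\,dQ_{z,w}(\om)$, where $Q_{z,w}$ is a probability measure,
and it is cyclic if $z,w\notin\Z$, see \cite{Ol}. Borodin and Olshanski
\cite[Theorem 10.1]{BO} proved the following.

\smallskip
\emph{If $\re(z+w)>-1/2$, then the image of $Q_{z,w}$ under $X$ is a
determinantal point process. Its correlation functions with respect to
Lebesgue measure are $\det[\K_{z,w}(x_i,x_j)]$, where $\K_{z,w}$ is the
continuous hypergeometric kernel.}
\smallskip

The kernel is given in \cite{BO} in closed form, in terms of the Gauss
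hypergeometric function; the coordinate used there is our $\zeta+1/2$. Gorin
\cite{Go} proved that, for non-integral parameters in this half-space, the
representations are pairwise disjoint up to complex conjugation of $z$ and $w$.
Osinenko \cite{Os} decomposed $T_{z,w}$ for integers $z,w$.

For $\re(z+w)\le-1/2$ the distinguished vector is lost. The parallel question
for measures on infinite matrices was raised in \cite{BO01} and answered by
Bufetov \cite{Bu} and Qiu \cite{Qiu}. We know of no earlier decomposition of
$T_{z,w}$ for non-integral parameters in this half-space, or for the case when
exactly one parameter is an integer. Note also that $X(\om)$ does not see
$\gamma^\pm$, nor which zeros come from $\beta^+$ and which from $\beta^-$. We
know of no earlier proof that no information is lost in this way.

\subsubsection{Formulation of the main result}
Put
$$\Delta(x)=\prod_{i<j}(x_i-x_j),\qquad
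\psi_{z,w}(\eta)=|\eta|^{2\re z}|1+\eta|^{2\re w}.$$
Let the index $p$ run over $\{0,1,2,\dots\}$ if $z\in\Z$, and let $p=0$
otherwise. Define the range of the index $r$ in the same way, using $w$.

\begin{thm}\label{main}
For every $(z,w)\in\C^2$ we have the multiplicity-free decomposition
$$T_{z,w}\cong\int_\Omega^\oplus T^\om\,dP_{z,w}(\om),\qquad
P_{z,w}=\sum_{p,r}P^{p,r}_{z,w},$$
where the $P^{p,r}_{z,w}$ are mutually singular $\sigma$-finite measures with
the following properties.
\begin{itemize}
\item[(i)] We have $\gamma^+=\gamma^-=0$ almost everywhere, and the map $X$ is
injective on a set of full $P_{z,w}$-measure.
\item[(ii)] If $z,w\notin\Z$, then $P_{z,w}=P_{z,w}^{0,0}$, and this measure is
infinite exactly when $\re(z+w)\le-1/2$. The measure $P^{0,0}_{z,w}$ is zero
exactly when $z,w\in\Z$ and $z+w<0$.
\item[(iii)] Let $P^{0,0}_{z,w}\ne0$. Take an integer $m\ge0$ with
$\re(z+w)+m>-1/2$, and put $\K=\K_{z+m,w}$. For Lebesgue almost every
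$y\in(-1,0)^m$, the multiplicative functional
$$\Psi_y(\om)=F_\om(y_1)^2\cdots F_\om(y_m)^2$$
is $P^{0,0}_{z,w}$-integrable and almost everywhere positive. After
normalization, the image of $\Psi_yP^{0,0}_{z,w}$ under $X$ is the
determinantal process with kernel
\begin{equation}\label{kernel}
\K^y(x,x')=\frac{1}{\det[\K(y_i,y_j)]}\,
\det\begin{pmatrix}\K(x,x')&\big(\K(x,y_j)\big)_j\\[1mm]
\big(\K(y_i,x')\big)_i&\big(\K(y_i,y_j)\big)_{i,j}\end{pmatrix}.
\end{equation}
\item[(iv)] Put $n=p+r$. The measure $P^{p,r}_{z,w}$ is the image of
\begin{equation}\label{blocks}
\Delta(x)^2\prod_{i=1}^n\frac{dx_i}{\psi_{z+n,w}(x_i)F_{\om'}(x_i)^2}\;
dP^{0,0}_{z+n,w}(\om'),
\end{equation}
taken on $x_1>\dots>x_p>0$, $-1>x_{p+1}>\dots>x_n$, under the map
$(x,\om')\mapsto\om$ given by
$F_\om(\zeta)=F_{\om'}(\zeta)\prod_i\zeta/(\zeta-x_i)$.
\end{itemize}
\end{thm}

In particular, every $T_{z,w}$ has a cyclic vector fixed by the diagonal
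subgroup, even when the distinguished vector does not exist.

\begin{thm}\label{disjoint}
Let $z,w,\tilde z,\tilde w\in\C$. If $\tilde z\in\{z,\bar z\}$ and
$\tilde w\in\{w,\bar w\}$, then $T_{z,w}$ and $T_{\tilde z,\tilde w}$ are
equivalent. In all other cases they are disjoint.
\end{thm}

\begin{rem}
No novelty is claimed for the decomposition when both parameters are integers,
which is the subject of \cite{Os}, or for Theorem \ref{disjoint} in the range
covered by \cite{Go}. The proofs simply do not need to exclude these cases.
\end{rem}

\subsubsection{The method}
The main idea comes from Bufetov and Qiu \cite{BQ}. They make an infinite
Pickrell decomposition measure finite by a rational multiplicative functional.
At finite level this is a Christoffel--Uvarov deformation of a Jacobi ensemble,
with zeros or poles that move with the scaling, and the kernel is found by
passing to the limit. Our ensembles are discrete and have a saturated region.
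We put the poles at lattice points of that region. The Uvarov deformation then
becomes the conditioning of another ensemble of the same family on the presence
of holes, and no new asymptotics of special functions is needed.

Some other ideas are also borrowed. Relations between conditioning and a shift
of parameters appear in \cite{BOz} for $z$-measures, in \cite{BuPalm} for the
Bessel process, and in \cite{BuO} for the gamma process. The use of products of
characters in Section 3 goes back to Vershik and Kerov \cite{VK} and to
Wassermann \cite{Wa}; a related finiteness theorem for matrices is proved in
\cite{BuFin}. The splitting into blocks and the likelihood ratio argument of
Section 5 follow the pattern of Kerov, Olshanski and Vershik \cite{KOV}, which
is also used in \cite{Go}.

\subsection{Organization of the paper}
Section 2 recalls standard facts and computes the embeddings \eqref{embed} on
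characters. Section 3 constructs the spectral measures and represents them as
scaling limits. Section 4 treats the Uvarov and Christoffel deformations and
proves parts (iii) and (iv) of Theorem \ref{main}. Section 5 proves part (i)
and Theorem \ref{disjoint}.

\section{Preliminary formulae.}

\subsection{Notation}
Let $\GT_N$ be the set of signatures $\la=(\la_1\ge\dots\ge\la_N)\in\Z^N$. We
write $\chi_\la$ for the irreducible character of $U(N)$ and $\Dim\la$ for its
dimension. The \emph{particles} of $\la$ are the points
$$\X(\la)=\{x_1>\dots>x_N\},\qquad x_i=\la_i-i+\tfrac12,$$
and $\Dim\la$ is proportional to $\Delta(x)$. For $\nu\in\GT_{N-1}$ we write
$\nu\prec\la$ if $\la_i\ge\nu_i\ge\la_{i+1}$ for all $i$. A \emph{path} is a
sequence $\la^k\prec\la^{k+1}\prec\cdots$ with $\la^N\in\GT_N$. The number of
paths from $\ka$ to $\la$ is $\Dim(\ka,\la)$. A function $\vp$ is
\emph{harmonic} at $\nu$ if $\vp(\nu)=\sum_{\la\succ\nu}\vp(\la)$.

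Let $c^\la_{\nu\ka}$ be the multiplicity of $\chi_\nu\otimes\chi_\ka$ in the
restriction of $\chi_\la$ to a block-diagonal subgroup $U(N-k)\times U(k)$. If
$c^\la_{\nu\ka}>0$, there are paths to $\la$ from both $\nu$ and $\ka$. Also
$\Dim(\ka,\la)=\sum_\nu c^\la_{\nu\ka}\Dim\nu$.

Let $\la^\pm$ be the Young diagrams formed by the positive and by the negative
parts of $\la\in\GT_N$. The point $\om(\la)\in\Omega$ has as $\alpha^\pm$ and
$\beta^\pm$ the modified Frobenius coordinates of $\la^\pm$ divided by $N$, and
$\delta^\pm=|\la^\pm|/N$. Then (see \cite{BO12})
\begin{equation}\label{Ffinite}
F_{\om(\la)}(\zeta)=\frac{\pi_N(N\zeta)}{\prod_i(N\zeta-x_i)},\qquad
\pi_N(t)=\prod_{i=1}^N\big(t+i-\tfrac12\big).
\end{equation}
Thus $N\cdot X(\om(\la))$ consists of the particles outside $(-N,0)$ and the
holes inside it.

\subsection{Standard facts}
We use the following results, for which see \cite{VK,OO,Ol}.

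(A) We have $\chi^\om|_{U(N)}=\sum_\la\vp_\om(\la)\chi_\la$, where
$\vp_\om(\la)\in[0,1]$ is continuous in $\om$ and harmonic in $\la$. Every
finite non-negative harmonic function on $\bigsqcup_{N\ge0}\GT_N$ equals
$\int\vp_\om\,dQ(\om)$ for a unique finite measure $Q$. Since $\chi^\om$ is
multiplicative,
\begin{equation}\label{mult}
\sum_\la c^\la_{\nu\ka}\vp_\om(\la)=\vp_\om(\nu)\vp_\om(\ka).
\end{equation}

(B) If $\om(\la^N)\to\om$, then $\Dim(\ka,\la^N)/\Dim\la^N\to\vp_\om(\ka)$. Let
$\M^\om$ be the probability measure on paths starting at level $0$ that gives
mass $\vp_\om(\la)$ to each initial segment ending at $\la$. Then
$\om(\la^N)\to\om$ for $\M^\om$-almost every path.

(C) Convergence in $\Omega$ is equivalent to uniform convergence of $\Phi_\om$
on the unit circle. The class of functions $\Phi_\om$ is closed under products
and contains $u^{\pm1}$.

(D) The commutant of $\int^\oplus T^\om dP$ consists of the multiplication
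operators. Two such direct integrals are disjoint if and only if their measures
are mutually singular.

It follows from (C) that $\om_n\to\om$ if and only if $F_{\om_n}\to F_\om$
locally uniformly on $\C\setminus\R$. One direction follows from the product
formula. For the other, note that the $\Phi_\om$ are characteristic functions
of probability distributions on $\Z$. The product formula also shows that
$F_\om(\zeta)$ is jointly continuous for $\zeta$ near $(-1,0)$, and that
$1/F_\om(\zeta)$ is jointly continuous for $\zeta\notin[-1,0]$.

\subsection{Explicit formulae for the embeddings}
Fix $N_0\ge0$ with $\Sigma+N_0>-1$, and consider levels $N\ge N_0$. Put
$$p(\la)=\#\{i:x_i>z\}\ \text{ if }z\in\Z,\qquad
r(\la)=\#\{i:x_i<-N-w\}\ \text{ if }w\in\Z,$$
and let the corresponding index be $0$ if the parameter is not an integer. Both
indices are non-decreasing along paths. A \emph{block} is a set of signatures
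with given values of $p$ and $r$.

Let $1/\Gamma^*$ coincide with $1/\Gamma$, except that at the zeros of
$1/\Gamma$ it is replaced by the derivative. Define
$$A_N(x)=\frac1{\Gamma^*(z-x+\frac12)\,\Gamma^*(w+N+x+\frac12)},\qquad
W_N=|A_N|^2.$$
With $\mathsf G$ denoting the Barnes function, define
\begin{equation}\label{MN}
\begin{gathered}
M_N^{z,w}(\la)=C_N(z,w)\,\Delta(x)^2\prod_{i=1}^NW_N(x_i),\\
C_N(z,w)=\frac{|\mathsf G(z+w+N+1)\,\mathsf G(z+\bar w+N+1)|^2}
{\mathsf G(N+1)\,\mathsf G(\Sigma+N+1)}.
\end{gathered}
\end{equation}
These numbers are positive. Unless $x+\frac12\in\{z,-w-N\}$, we have
\begin{equation}\label{ratio}
\frac{W_N(x+1)}{W_N(x)}=\frac{|x+\frac12-z|^2}{|x+\frac12+w+N|^2}.
\end{equation}
The reflection $\la\mapsto(-\la_N,\dots,-\la_1)$ preserves \eqref{MN} if we
exchange $z$ with $w$, and it exchanges $p$ with $r$.

Let $E_\nu$ be the projection onto the $\nu$-isotypic component for the first
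factor of $G(N-1)$, where $\nu\in\GT_{N-1}$.

\begin{lem}\label{lem-embed}
There are multiples $e_\la$ of $\chi_\la$ with $\|e_\la\|^2=M_N^{z,w}(\la)$
such that
$$L_Ne_\nu=\sum_\la E_\nu e_\la,$$
where the sum is over all $\la\succ\nu$ in the block of $\nu$.
\end{lem}

\begin{proof}
Branching from $U(N)$ to $U(N-1)$ is multiplicity-free, and $L_N$ is an
intertwiner. Hence
$\sigma_N^{1/2}L_N\chi_\nu=\sum_{\la\succ\nu}t(\nu,\la)E_\nu\chi_\la$, and the
coefficients are holomorphic in $(z,w)$ on the half-space $\Sigma+N>0$.

For $\Sigma>-1$ and $z,w\notin\Z$ we have $\sigma_N^{1/2}L_Nf_{N-1}=f_N$, and
the coefficient of $\chi_\la$ in $f_N$ is
$\prod_{i=1}^N\Gamma(z+w+i)\cdot\Delta(x)\prod_iA_N(x_i)$, see \cite{Ol}.
Writing $x'$ for the particles of $\nu$, we get
$$t(\nu,\la)=\Gamma(z+w+N)\,
\frac{\Delta(x)\prod_iA_N(x_i)}{\Delta(x')\prod_iA_{N-1}(x_i')}.$$
By analytic continuation this holds for all non-integral $z,w$ with
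$\Sigma+N>0$. For the remaining parameters, apply it to
$(z+\varepsilon,w+\varepsilon)$. As $\varepsilon\to0$, the result is asymptotic
to $\varepsilon^{p(\la)-p(\nu)+r(\la)-r(\nu)}$ times the same expression at
$(z,w)$. So the formula persists within a block, and $t(\nu,\la)=0$ if the
block changes.

Now put $e_\la=b_N\Delta(x)\prod_iA_N(x_i)\,\chi_\la$, where
$|b_{N_0}|^2=C_{N_0}$ and $b_N=b_{N-1}\Gamma(z+w+N)\sigma_N^{-1/2}$. The
relation $\mathsf G(t+1)=\Gamma(t)\mathsf G(t)$ gives $|b_N|^2=C_N$.
\end{proof}

Therefore $T_{z,w}=\bigoplus_{p,r}T_{z,w}^{p,r}$, where $T_{z,w}^{p,r}$ is
generated by the vectors $e_\la$ of one block.

\section{Spectral measures as scaling limits.}

Fix a non-empty block $B$ with indices $(p,r)$. Let $I$ be the set of
signatures of levels $N\ge N_0$ with $p(\la)\ge p$ and $r(\la)\ge r$. A path
that enters $I$ stays in $I$. Put
$$\vp(\la)=M_N^{z,w}(\la)/\Dim\la\quad\text{for }\la\in B,\qquad
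\vp(\la)=0\quad\text{otherwise}.$$
Since $L_N$ is an isometry and $\|E_\nu\chi_\la\|^2=\Dim\nu/\Dim\la$, Lemma
\ref{lem-embed} shows that $\vp$ is harmonic on $I$. By \emph{the chain} we
mean the Markov chain on $B$ with transition probabilities $\vp(\la)/\vp(\nu)$,
$\nu\prec\la$.

\subsection{Auxiliary finite measures}
For $\ka\in I$ and any signature $\nu$ of any level $\ge0$, put
$$\vp^\ka(\nu)=\sum_\la c^\la_{\nu\ka}\vp(\la).$$
Only signatures $\la\in I$ occur in this sum. Restricting in two orders gives
$\sum_{\nu'\succ\nu}c^{\la'}_{\nu'\ka}=\sum_{\la\prec\la'}c^\la_{\nu\ka}$. Hence
$\vp^\ka$ is harmonic on all levels, with $\vp^\ka(\varnothing)=\vp(\ka)$. By
(A), there is a measure $P^\ka$ of mass $\vp(\ka)$ with
$\vp^\ka=\int\vp_\om\,dP^\ka$.

Let $\ka,\ka'\in I$. The sum
$\sum_\mu c^\mu_{\nu\ka'}\vp^\ka(\mu)$ is symmetric in $\ka$ and $\ka'$, because
$\sum_\mu c^\mu_{\nu\ka'}c^\la_{\mu\ka}$ is the multiplicity of
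$\chi_\nu\otimes\chi_{\ka'}\otimes\chi_\ka$ in $\chi_\la$. By \eqref{mult} the
sum equals $\int\vp_\om(\nu)\vp_\om(\ka')\,dP^\ka$. Uniqueness in (A) gives
\begin{equation}\label{consistent}
\vp_\om(\ka')\,dP^\ka(\om)=\vp_\om(\ka)\,dP^{\ka'}(\om).
\end{equation}

\subsection{Growth of the rows}

\begin{lem}\label{growth}
Start the chain at $\ka\in B$. Almost surely, the following holds as
$N\to\infty$.
\begin{itemize}
\item[(a)] If $z\notin\Z$, then $\la_j^N\to\infty$ for every $j$.
\item[(b)] If $z\in\Z$, then $\la_j^N\to\infty$ for $j\le p$, and
$\la_j^N\to z+p$ for $j>p$.
\end{itemize}
The same holds for $-\la^N_{N+1-j}$, with $(w,r)$ in place of $(z,p)$.
\end{lem}

\begin{proof}
Let $\ka\in\GT_k$. We first show that for every $\varepsilon>0$ there is $C$
such that, for all large $N$,
\begin{equation}\label{middle}
\Prob\big(\la^N_{\lfloor N/2\rfloor}<-C\big)\le\varepsilon.
\end{equation}
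The weights $c^\la_{\nu\ka}\Dim\nu\,\vp(\la)/\vp(\ka)$ couple $\la^N$ with a
signature $\nu\in\GT_{N-k}$ such that $\la^N_i\ge\nu_i$. The law of $\nu$ is
$\Dim\nu\,\vp^\ka(\nu)/\vp(\ka)$. By (B), the variables $|\nu^-|/N$ are tight.
If $\nu_{\lfloor N/2\rfloor}<-C$, then $|\nu^-|\ge C(N/2-k)$. This proves
\eqref{middle}.

The sequence $\la_j^N$ is non-decreasing in $N$. Let $\ell_j$ be its limit, and
put $\la_0^N=\ell_0=\infty$. We claim that, for an integer $a$ with
$a-j+1\ne z$, the event $\ell_j=a<\ell_{j-1}$ has probability zero. Fix $N_1$
and consider the decreasing events
$$\mathcal E_N=\{\la_j^{N_1}=\la_j^N=a<\la_{j-1}^{N_1}\},\qquad
\mathcal E=\bigcap_N\mathcal E_N.$$
It suffices to prove that $\Prob(\mathcal E)=0$.

Let $N$ be large, and take a path up to level $N$ in $\mathcal E_N$. Increase
$\la_j^N$ by one. We obtain a path in $B$ that belongs to
$\mathcal E_{N-1}\setminus\mathcal E_N$, and this operation is injective. It
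multiplies the probability of the path by
$$\frac{W_N(x_j+1)}{W_N(x_j)}\prod_{i\ne j}\frac{x_j+1-x_i}{x_j-x_i}.$$
By \eqref{ratio}, the first factor is at least $cN^{-2}$ with $c>0$. For $i<j$
we have $x_i-x_j\ge2$, so the corresponding factor is at least $1/2$. The
factors with $i>j$ exceed $1$. If $\la^N_{\lfloor N/2\rfloor}\ge-C$, then
$x_j-x_i\le|a|+C+i$ for $j<i\le N/2$, and the product of these factors is at
least a positive constant times $N$. Hence
$$\Prob(\mathcal E_{N-1}\setminus\mathcal E_N)\ge
\frac{c'}N\big(\Prob(\mathcal E)-\varepsilon\big)$$
with $c'>0$ independent of $N$. The left side is summable, so
$\Prob(\mathcal E)\le\varepsilon$. The claim follows.

The claim gives (a) at once. In case (b) we have $x_p>z>x_{p+1}$ at all times.
So $\ell_{p+1}$ is finite, and $\ell_j-j+1=z$ is possible only for $j=p+1$.
Thus $\ell_1=\dots=\ell_p=\infty$ and $z+p=\ell_{p+1}=\ell_{p+2}=\cdots$. The
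last assertion follows by reflection.
\end{proof}

Call $\la$ \emph{split} if $c^\la_{\nu\ka}>0$ for some $\nu,\ka\in I$.

\begin{lem}\label{split}
Almost surely, the state $\la^N$ of the chain is split for all large $N$.
\end{lem}

\begin{proof}
If $p=r=0$, every signature of level at least $2N_0$ is split. By reflection we
may otherwise assume that $p\ge1$. We use two standard properties of the
numbers $c^\la_{\nu\ka}$.
\begin{itemize}
\item $c^\la_{\nu\ka}>0$ if $\nu$ and $\ka$ are obtained by distributing the
parts of $\la$ between two signatures. Indeed, the extremal vector of weight
$(\nu,\ka)$ is a highest weight vector for the subgroup.
\item The triples with $c^\la_{\nu\ka}>0$ form a semigroup under addition.
Indeed, highest weight vectors for the subgroup can be multiplied in the
Borel--Weil realization.
\end{itemize}
Fix $k\ge\max(N_0,p+r)$ and a large integer $c$. Put
$\mu_n=(c^p,0^{n-p-r},(-c)^r)\in\GT_n$, where exponents denote repetition. By
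Lemma \ref{growth}, for large $N$ the difference $\la^N-\mu_N$ is a signature
with at least $k$ parts equal to $z+p$. Let $\ka'$ consist of $k$ such parts,
and let $\nu$ consist of the remaining parts. Then
$c^{\la^N-\mu_N}_{\nu\ka'}>0$ and $c^{\mu_N}_{0\,\mu_k}>0$. So
$c^{\la^N}_{\nu\ka}>0$ with $\ka=\ka'+\mu_k$. We have $\ka\in I$ because $c$ is
large. We have $\nu\in I$ for large $N$, because its first $p$ parts tend to
$\infty$ and its last $r$ parts tend to $-\infty$.
\end{proof}

\subsection{Construction of the spectral measure}
Define the open sets
$$O_\ka=\{\om:\vp_\om(\ka)>0\},\qquad\Omega_I=\bigcup_{\ka\in I}O_\ka,\qquad
\Omega^{p,r}=\{\om:\alpha_p^+>0,\ \alpha_r^->0\},$$
where conditions with index $0$ are void. If $\om\in\Omega^{p,r}$, then by (B)
almost every path for $\M^\om$ enters $I$. Hence
$\Omega^{p,r}\subset\Omega_I$.

\begin{prop}\label{measure}
There is a unique Radon measure $P=P_{z,w}^{p,r}$ on $\Omega_I$ such that
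\begin{equation}\label{intrep}
\vp(\la)=\int\vp_\om(\la)\,dP(\om),\qquad\la\in I.
\end{equation}
It is concentrated on $\Omega^{p,r}$. If $z\in\Z$, then almost every $\om$ has
exactly $p$ non-zero coordinates $\alpha^+_i$. If $w\in\Z$, then almost every
$\om$ has exactly $r$ non-zero coordinates $\alpha_i^-$.
\end{prop}

\begin{proof}
If \eqref{intrep} holds, then \eqref{mult} and (A) give
$P^\ka=\vp_\om(\ka)P$. This proves uniqueness. Conversely, by
\eqref{consistent} the measures $P^\ka/\vp_\om(\ka)$ on the sets $O_\ka$ glue to
a Radon measure $P$, and $P^\ka=\vp_\om(\ka)P$ on $\Omega_I$. The defect
$$d(\ka)=\vp(\ka)-\int\vp_\om(\ka)\,dP=P^\ka(\Omega\setminus\Omega_I)$$
is harmonic on $I$, and $0\le d\le\vp$. For $\nu,\ka\in I$, formula \eqref{mult}
gives
$$\sum_\la c^\la_{\nu\ka}d(\la)
=\int_\Omega\vp_\om(\nu)\,dP^\ka-\int_{\Omega_I}\vp_\om(\nu)\,dP^\ka=0.$$
So $d$ vanishes on split signatures. For $\ka\in B$ we therefore have
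$$d(\ka)=\sum_{\la\in\GT_N}\Dim(\ka,\la)d(\la)\le
\vp(\ka)\Prob(\la^N\text{ is not split}),$$
where the chain starts at $\ka$. The right side tends to $0$ by Lemma
\ref{split}. This proves \eqref{intrep}.

Put $\M=\int\M^\om dP$. By \eqref{intrep}, the set of paths through
$\ka\in B$ has finite $\M$-measure, and the conditional law of the continuation
of the path is the chain. Almost no path meets $I\setminus B$. Hence, for
$P$-almost every $\om$, the conclusions of Lemma \ref{growth} hold with positive
$\M^\om$-probability.

Let $z\in\Z$ and take such an $\om$. Since $\la^N_{p+1}$ is bounded, the diagram
$(\la^N)^+$ has a bounded number of Frobenius coordinates. By (B), the point
$\om$ has $\gamma^+=0$, some number $p'\le p$ of non-zero $\alpha_i^+$, and a
finite number $q$ of non-zero $\beta_i^+$. The factors of $\chi^\om$ with index
``$-$'' involve only signatures with $\la_1\le0$. By the Pieri rules, each
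$\beta^+$-factor adds a vertical strip and each $\alpha^+$-factor adds a
horizontal strip. So $\vp_\om(\la)=0$ unless $\la_{p'+1}\le q$. Since
$\la_j^N\to\infty$ for $j\le p$, we get $p'=p$. The argument for $w$ is the
same.
\end{proof}

Thus the measures attached to different blocks are mutually singular. For an
empty block we put $P^{p,r}_{z,w}=0$.

\begin{prop}\label{vague}
For every continuous $f$ with compact support in $\Omega^{p,r}$,
$$\lim_{N\to\infty}\sum_{\la\in B\cap\GT_N}M_N^{z,w}(\la)f(\om(\la))
=\int f\,dP^{p,r}_{z,w}.$$
\end{prop}

\begin{proof}
Using a partition of unity, we may assume that the support of $f$ lies in one
set $O_\ka$, with $\ka\in I\cap\GT_k$. By (B) and compactness,
$\Dim(\ka,\la)/\Dim\la$ is bounded away from zero when $N$ is large and
$f(\om(\la))\ne0$. The sum is then equal to
$$\int_{\{\la^k=\ka\}}
\frac{f(\om(\la^N))\Dim\la^N}{\Dim\ka\,\Dim(\ka,\la^N)}\,d\M.$$
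The domain has finite measure and the integrand is uniformly bounded. By (B),
the integrand tends $\M^\om$-almost surely to $f(\om)/(\Dim\ka\,\vp_\om(\ka))$.
Since $\M^\om(\la^k=\ka)=\Dim\ka\,\vp_\om(\ka)$, dominated convergence completes
the proof.
\end{proof}

\subsection{The direct integral}

\begin{prop}\label{integral}
We have $T_{z,w}^{p,r}\cong\int^\oplus T^\om\,dP^{p,r}_{z,w}(\om)$.
\end{prop}

\begin{proof}
For $\la\in B\cap\GT_N$, let $\xi_\om^\la$ be the $\la$-isotypic component of
$\xi_\om$ for the first factor of $G(N)$. Its matrix coefficient on $G(N)$ is
$\vp_\om(\la)\chi_\la(g_1g_2^{-1})$. By \eqref{intrep}, the field
$\xi^\la=(\xi_\om^\la)_\om$ belongs to the direct integral. Its matrix
coefficient is $\vp(\la)\chi_\la(g_1g_2^{-1})$, which is also that of $e_\la$.

Hence $e_\la\mapsto\xi^\la$ extends to an isometric $G(N)$-intertwiner $J_N$,
defined on the part of $L^2(U(N))$ that corresponds to $B$. We have
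$\xi_\om^\nu=\sum_{\la\succ\nu}E_\nu\xi_\om^\la$, and the terms with
$\la\notin B$ vanish almost everywhere. By Lemma \ref{lem-embed},
$J_NL_N=J_{N-1}$. This gives an isometric embedding of $T^{p,r}_{z,w}$ into the
direct integral. By (D), its image consists of all fields supported on some
Borel set. For almost every $\om$, some $\xi^\la_\om$ with $\la\in B$ is
non-zero. So that set has full measure.
\end{proof}

This proves the decomposition in Theorem \ref{main}. Let us check part (ii). If
$z,w\notin\Z$, there is only one block, and
$P_{z,w}(\Omega)=\sum_\la M_N^{z,w}(\la)$. As $x_1\to\infty$ with the other
particles fixed, $M_N^{z,w}(\la)$ is of order $x_1^{-\Sigma-2}$. So the mass is
infinite for $\Sigma\le-1$. If $\Sigma>-1$, we may take $N_0=0$. Then
$e_\varnothing$ is a multiple of the distinguished vector, and for all such
$z,w$,
\begin{equation}\label{finite}
P^{0,0}_{z,w}=C_0(z,w)\,Q_{z,w}.
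\end{equation}
Finally, the block $(0,0)$ is empty exactly when $z,w\in\Z$ and the interval
$(-N-w,z)$ has no room for $N$ particles, that is, when $z+w<0$.

\section{Scaling limits of Christoffel--Uvarov deformations.}

Formula \eqref{MN} defines a discrete orthogonal polynomial ensemble, possibly
of infinite mass. By \eqref{Ffinite}, multiplying it by $F_{\om(\la)}(\eta)^2$
amounts to dividing the weight by $(x-N\eta)^2$. This is an Uvarov deformation.
Multiplying by $F_{\om(\la)}(\eta)^{-2}$ is a Christoffel deformation.

Define $\om^\eta$ and $\om_\eta$ by
$$F_{\om^\eta}(\zeta)=F_\om(\zeta)\frac{\zeta-\eta}{\zeta},\qquad
F_{\om_\eta}(\zeta)=F_\om(\zeta)\frac{\zeta}{\zeta-\eta}.$$
For $\eta\in(-1,0)$, the first operation adds the point $\eta$ to $X(\om)$, and
the second removes it if it is present. For $\eta\notin[-1,0]$ their roles are
exchanged. By (C), in these cases the results are points of $\Omega$ that depend
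continuously on $(\eta,\om)$. Neither operation changes $\gamma^\pm$.

\subsection{Explicit formulae at finite level}
Let $\la\in\GT_N$ and $y\in\X(\la)$. Define $\la'\in\GT_{N-1}$, $\eta$ and
$\eta'$ by
$$\X(\la')=\big(\X(\la)\setminus\{y\}\big)+1,\qquad
\eta=\frac yN,\qquad\eta'=\frac{y+1}{N-1}.$$
We always regard $\la'$ with the parameters $(z+1,w)$. Since
$\pi_N(t)=(t+\frac12)\pi_{N-1}(t+1)$, formula \eqref{Ffinite} gives
\begin{equation}\label{Fshift}
F_{\om(\la')}\Big(\frac{N\zeta+1}{N-1}\Big)
=F_{\om(\la)}(\zeta)\,\frac{N\zeta-y}{N\zeta+\frac12}.
\end{equation}
The weight for $(z+1,w)$ at level $N-1$, evaluated at $x+1$, equals $W_N(x)$.
Also $C_N(z,w)/C_{N-1}(z+1,w)=\Gamma(\Sigma+N+1)/\Gamma(N)$. Hence
\begin{equation}\label{remove}
M_N^{z,w}(\la)=\frac{\Gamma(\Sigma+N+1)}{\Gamma(N)}\,W_N(y)
\prod_{x\in\X(\la)\setminus\{y\}}(y-x)^2\cdot M_{N-1}^{z+1,w}(\la').
\end{equation}
The ratio of gamma functions is asymptotic to $N^{\Sigma+1}$.

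\subsection{Case I: poles in the saturated region}

\begin{prop}\label{uvarov}
For all $z,w,p,r$ and every Borel function $f\ge0$,
\begin{multline}\label{eq-uvarov}
\int\sum_{\eta\in X(\om')\cap(-1,0)}f(\eta,\om'_\eta)\,dP^{p,r}_{z+1,w}(\om')\\
=\int\!\!\int_{-1}^0f(\eta,\om)\,\psi_{z,w}(\eta)F_\om(\eta)^2\,d\eta\,
dP^{p,r}_{z,w}(\om).
\end{multline}
\end{prop}

\begin{proof}
It suffices to take $f$ continuous with compact support in
$(-1,0)\times\Omega^{p,r}$. Let $y\in(-N,0)$ be a half-integer. By
\eqref{Ffinite},
$$F_{\om(\la)}(y/N)=\frac{\pi_N'(y)}{\prod_{x\in\X(\la)\setminus\{y\}}(y-x)}
\quad\text{if }y\in\X(\la),$$
and $F_{\om(\la)}(y/N)=0$ otherwise. We have
$|\pi_N'(y)|=\Gamma(\frac12-y)\Gamma(N+y+\frac12)$. So Stirling's formula gives
$$W_N(y)\pi_N'(y)^2=(1+o(1))\,N^{-\Sigma}/\psi_{z,w}(\eta),$$
uniformly for $\eta$ in compact subsets of $(-1,0)$. Thus \eqref{remove} becomes
\begin{equation}\label{finite-uvarov}
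M_{N-1}^{z+1,w}(\la')=\frac{1+o(1)}N\,\psi_{z,w}(\eta)F_{\om(\la)}(\eta)^2
M_N^{z,w}(\la),
\end{equation}
where the error term does not depend on $\la$.

For such $\eta$ and large $N$, the map $(\la,y)\mapsto(\la',y+1)$ preserves the
block indices. It is a bijection from signatures with a marked particle to
signatures with a marked hole. Multiply \eqref{finite-uvarov} by
$f(\eta,\om(\la))$ and sum over the block and over $y$.

On the right we may include all half-integers $y$, since the extra terms
vanish. The sum over $y$ is then a Riemann sum that converges uniformly in
$\om(\la)$. By Proposition \ref{vague}, the limit is the right side of
\eqref{eq-uvarov}.

On the left, compare the points $(\eta,\om(\la))$ and
$(\eta',\om(\la')_{\eta'})$. If one of them converges along a sequence, then by
\eqref{Fshift} the other converges to the same limit. So the values of $f$ at
these points differ by $o(1)$, uniformly. Moreover, for large $N$ both values
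vanish unless $(\eta',\om(\la'))$ lies in a fixed compact subset of
$(-1,0)\times\Omega^{p,r}$. The total weight of such pairs is bounded, by
Proposition \ref{vague} and because the number of zeros in a compact interval is
bounded on compact subsets of $\Omega$. Hence, up to $o(1)$, the left side is
$$\sum_{\la'}M_{N-1}^{z+1,w}(\la')\,h(\om(\la')),\qquad
h(\om')=\sum_{\eta\in X(\om')\cap(-1,0)}f(\eta,\om'_\eta).$$
The function $h$ is continuous by Hurwitz's theorem. Its support lies in the
image of the support of $f$ under $(\eta,\om)\mapsto\om^\eta$, which is a compact
subset of $\Omega^{p,r}$. A second application of Proposition \ref{vague}
finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
We have
$$\psi_{z+1,w}(y_2)F_{\om^{y_1}}(y_2)^2
=(y_1-y_2)^2\psi_{z,w}(y_2)F_\om(y_2)^2.$$
So applying Proposition \ref{uvarov} $m$ times gives
\begin{multline*}
\int\sum_yf(y,\om'_y)\,dP^{0,0}_{z+m,w}(\om')\\
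=\int\!\!\int_{(-1,0)^m}f(y,\om)\,\Delta(y)^2\prod_j\psi_{z,w}(y_j)\,
\Psi_y(\om)\,dy\,dP^{0,0}_{z,w}(\om).
\end{multline*}
Here the sum is over ordered $m$-tuples of distinct elements of the multiset
$X(\om')\cap(-1,0)$, and $\om'_y$ is obtained by removing them.

Take $f(y,\om)=f_0(y)\sum f_1(x_1,\dots,x_k)$, where the sum is over ordered
$k$-tuples of distinct elements of $X(\om)$. By \eqref{finite} and the
Borodin--Olshanski theorem, the left side is $C_0(z+m,w)$ times the integral of
$f_0f_1$ against the minor of $\K$ on the points
$x_1,\dots,x_k,y_1,\dots,y_m$. Hence, for almost every $y$ and all $k\ge0$, the
$k$-th factorial moment measure of $X$ under $\Psi_yP^{0,0}_{z,w}$ has density
$$\frac{C_0(z+m,w)}{\Delta(y)^2\prod_j\psi_{z,w}(y_j)}\,
\det\big[\K(a,b)\big]_{a,b\in\{x_1,\dots,x_k,y_1,\dots,y_m\}}.$$
For $k=0$ this shows that $\Psi_y$ is integrable. Each $F_\om$ has only
countably many zeros. So, by Fubini's theorem, for almost every $y$ the function
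$\Psi_y$ is positive almost everywhere. In particular
$\det[\K(y_i,y_j)]\ne0$. Dividing by the total mass and taking the Schur
complement, we obtain the correlation functions $\det[\K^y(x_i,x_j)]$.
\end{proof}

\subsection{Case II: zeros outside the saturated region}

\begin{prop}\label{christoffel}
Assume one of the following:
\begin{itemize}
\item $z\in\Z$, $p\ge1$, $J=(0,\infty)$ and $(p',r')=(p-1,r)$;
\item $w\in\Z$, $r\ge1$, $J=(-\infty,-1)$ and $(p',r')=(p,r-1)$.
\end{itemize}
Then for every Borel function $f\ge0$,
$$\int\sum_{\eta\in X(\om)\cap J}f(\eta,\om^\eta)\,dP^{p,r}_{z,w}(\om)
=\int\!\!\int_J\frac{f(\eta,\om')\,d\eta}{\psi_{z+1,w}(\eta)F_{\om'}(\eta)^2}
\,dP^{p',r'}_{z+1,w}(\om').$$
\end{prop}

\begin{proof}
Let $\eta$ range over a compact subset of $J$, and let $N$ be large. Removing
the particle $y$ changes the block indices from $(p,r)$ to $(p',r')$. By
\eqref{Ffinite},
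$$\prod_{x\in\X(\la)\setminus\{y\}}(y-x)
=\frac{\pi_{N-1}(y+1)}{F_{\om(\la')}(\eta')}.$$
In the two cases, $W_N(y)\pi_{N-1}(y+1)^2$ is equal respectively to
$$\left|\frac{\Gamma(y-z+\frac12)\,\Gamma(y+N+\frac12)}
{\Gamma(y+\frac32)\,\Gamma(y+N+w+\frac12)}\right|^2,\qquad
\left|\frac{\Gamma(\frac12-y-N-w)\,\Gamma(-y-\frac12)}
{\Gamma(\frac12-y-N)\,\Gamma(z-y+\frac12)}\right|^2.$$
Both expressions are asymptotic to $N^{-\Sigma-2}/\psi_{z+1,w}(\eta')$. So
\eqref{remove} becomes
$$M_N^{z,w}(\la)=\frac{1+o(1)}N\cdot
\frac{M_{N-1}^{z+1,w}(\la')}{\psi_{z+1,w}(\eta')F_{\om(\la')}(\eta')^2}.$$
For a given $\la'$, the excluded values of $y$ are those with
$y+1\in\X(\la')$, and at these values the right side vanishes. Multiply by
$f(\eta',\om(\la'))$, where $f$ is continuous with compact support in
$J\times\Omega^{p',r'}$, and sum. The limit is taken as in the proof of
Proposition \ref{uvarov}, with the roles of $\la$ and $\la'$ exchanged and with
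poles in place of zeros.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iv)]
Apply Proposition \ref{christoffel} $p$ times with $J=(0,\infty)$ and $r$ times
with $J=(-\infty,-1)$. The factor $\Delta(x)^2$ arises from the identity
$$\psi_{z,w}(x_2)F_{\om_{x_1}}(x_2)^2
=(x_1-x_2)^{-2}\psi_{z+1,w}(x_2)F_\om(x_2)^2.$$
By Proposition \ref{measure}, for almost every $\om$ there are exactly $p!\,r!$
ordered choices of the removed points. Restricting to decreasing $x$ cancels
this factor and gives \eqref{blocks}.
\end{proof}

\section{The parameters $\gamma^\pm$ and disjointness.}

\subsection{Vanishing of $\gamma^\pm$}

\begin{prop}\label{gamma}
We have $\gamma^+=\gamma^-=0$ almost everywhere with respect to $P_{z,w}$.
\end{prop}

\begin{proof}
By Theorem \ref{main}(iv) it suffices to treat $P=P^{0,0}_{z,w}$. Taking the
indicator of $\{\gamma^++\gamma^->0\}$ in \eqref{eq-uvarov}, we see that the
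statement for $(z+1,w)$ implies the statement for $(z,w)$. So we may assume
that $\Sigma>0$ and $N_0=0$. Put
$$g(u)=\sum_{k\in\Z}\frac{u^k}{|\Gamma(z-k+2)\Gamma(w+k+1)|^2},\qquad
\theta=u\frac d{du}.$$
The coefficients are $O(|k|^{-\Sigma-4})$, so $g$ is twice continuously
differentiable on the unit circle. By \eqref{intrep} at level $2$ and Weyl's
character formula, for distinct $u_1,u_2$ on the circle,
\begin{equation}\label{level2}
\int\Phi_\om(u_1)\Phi_\om(u_2)\,dP
=C_2(z,w)\,\frac{\theta g(u_1)\,g(u_2)-g(u_1)\,\theta g(u_2)}{u_1-u_2}.
\end{equation}
The recurrence for the coefficients of $g$ gives the hypergeometric equation
$$(\theta+w)(\theta+\bar w)g=u(\theta-z-1)(\theta-\bar z-1)g.$$
Thus $g$ continues analytically from the upper semicircle to the upper
half-plane, and from the lower semicircle to the lower half-plane. Both
continuations have at most power growth at the regular singular points
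$0,1,\infty$.

The map $u(t)=i(1+it)/(1-it)$ sends the unit disc onto the upper half-plane, and
it sends $(-1,1)$ onto the upper semicircle. For $t,t'\in(-1,1)$ put
$$H(t,t')=\int\Phi_\om(u(t))\overline{\Phi_\om(u(t'))}\,dP.$$
This is \eqref{level2} with $u_1=u(t)$ and $u_2=1/u(t')$. So $H$ extends
holomorphically to the bidisc, and for some $A>0$,
$$|H(t,t')|\le C(1-|t|)^{-A}(1-|t'|)^{-A}.$$
By Cauchy's estimates, its Taylor coefficients satisfy $H_{nn}=O(n^{2A})$.

Write $\Phi_\om(u(t))=\sum_na_n(\om)t^n$. Each $a_n(\om)$ is a limit of divided
differences at real points. The squared $L^2(P)$-norms of these divided
differences tend to $H_{nn}$. So Fatou's lemma gives
$\int|a_n|^2dP\le H_{nn}$, and therefore
$$\|\Phi_\om(u(t))\|_{L^2(P)}\le C'(1-|t|)^{-A-1}.$$
In particular, the norms of $\Phi_\om(R^{\pm1}e^{i\pi/4})$ grow at most like a
power of $R$ as $R\to\infty$.

On the other hand, the product formula and the summability of $\alpha_i^\pm$ and
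$\beta_i^\pm$ show that, for every $\om$,
$$\log|\Phi_\om(R^{\pm1}e^{i\pi/4})|=\gamma^\pm R/\sqrt2+o(R).$$
By Fatou's lemma again, $\gamma^\pm=0$ almost everywhere.
\end{proof}

\subsection{Proof of Theorem \ref{disjoint}}
The numbers \eqref{MN} do not change if $z$ or $w$ is conjugated. This proves
the first assertion. For the second, suppose that the representations are not
disjoint. By reflection it suffices to prove that $\tilde z\in\{z,\bar z\}$.

By (D), there are blocks $B,\tilde B$ and a non-zero finite measure $Q$ that is
dominated by both of the corresponding spectral measures. Let $\vp,\tilde\vp$ be
the harmonic functions of the two blocks, and put $\mathbf Q=\int\M^\om dQ$. By
Proposition \ref{measure}, $\mathbf Q$-almost every path eventually lies in
$B\cap\tilde B$, and it satisfies Lemma \ref{growth} for both pairs of
parameters. The limits of the rows show whether $z$ is an integer, and in that
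case they determine $z$. So we may assume that $z,\tilde z\notin\Z$.

Put $q=\int\vp_\om dQ$, and choose $\ka\in B\cap\tilde B$ with $q(\ka)>0$. For
the chain of $B$ started at $\ka$, the sequence $q(\la^N)/\vp(\la^N)$ is a
bounded martingale. Its limit is the density of $\mathbf Q$ on the paths through
$\ka$, so it is positive $\mathbf Q$-almost surely on these paths. The same
holds for $\tilde B$. Hence, with positive probability for the chain of $B$,
\begin{equation}\label{converges}
R_N=\tilde\vp(\la^N)/\vp(\la^N)\quad\text{converges to a limit in }(0,\infty).
\end{equation}

Suppose that $\tilde z\notin\{z,\bar z\}$. Then there is an integer $c$ with
$$\vartheta=|c-\tilde z|^2/|c-z|^2\ne1.$$
Let $\mathcal A_N$ be the event that the number of particles to the right of $c$
increases at step $N$. By Lemma \ref{growth}(a), these events occur infinitely
often almost surely. Let $\mathcal D_N$ be the event
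$|R_N-R_{N-1}|\ge\varepsilon R_{N-1}$. We show that, for small $\varepsilon>0$,
some $c'>0$ and all large $N$,
\begin{equation}\label{compare}
\Prob(\mathcal D_N\mid\la^{N-1})\ge c'\Prob(\mathcal A_N\mid\la^{N-1}).
\end{equation}
By L\'evy's extension of the Borel--Cantelli lemma, the events $\mathcal D_N$
then occur infinitely often almost surely. This contradicts \eqref{converges}.

Let $j-1$ be the number of particles of $\la^{N-1}$ to the right of $c$, and put
$x_0=c-\frac12$. By interlacing, $\mathcal A_N$ is the event that the particle
$x_j$ of $\la^N$ exceeds $x_0$. Condition also on the other particles of
$\la^N$. Then $x_j$ ranges over a lattice interval, with probabilities
proportional to
$$\rho(x)=W_N(x)\prod_{i\ne j}|x-x_i|.$$
If $\mathcal A_N$ is possible, this interval contains both $x_0$ and $x_0+1$, and
$x_i\le x_0-(i-j)$ for $i>j$. Put $A=|c|+|z|+|w|$. For $d\ge0$ and $N>A$,
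formula \eqref{ratio} gives, within the interval,
$$\frac{\rho(x_0+d+1)}{\rho(x_0+d)}
\le\frac{(d+A)^2}{(N+d-A)^2}\cdot\frac{N+d}{d+1}.$$
Here the factors with $i<j$ are at most $1$, and those with $i>j$ have been
bounded by a telescoping product. The right side decreases in $N$. For fixed
$N$ it equals $1-(N+1-4A)/d+O(d^{-2})$ as $d\to\infty$. So there is a constant
$C$ such that, for all large $N$,
\begin{equation}\label{jump}
\sum_{x>x_0}\rho(x)\le C\min\{\rho(x_0),\rho(x_0+1)\}.
\end{equation}

Now compare the values of $R_N$ for $x_j=x_0$ and for $x_j=x_0+1$. Either both
are zero, or by \eqref{ratio} the second is
$$\vartheta\,\frac{|w+N+c|^2}{|\tilde w+N+c|^2}=\vartheta+o(1)$$
times the first. If $\varepsilon$ is small and $N$ is large, at least one of
these two positions therefore realizes $\mathcal D_N$. Together with
\eqref{jump}, this proves \eqref{compare}. \qed

\subsection{End of the proof of Theorem \ref{main}}
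It remains to prove that $X$ is injective on a set of full measure. Let $S$ be
the transformation of $\Omega$ given by $\Phi_{S\om}(u)=u\Phi_\om(u)$. Adding
$k$ to all parts of $\la$ transforms $M_N^{z,w}$ into $M_N^{z+k,w-k}$ and
preserves the block indices. By uniqueness in Proposition \ref{measure}, the map
$S^k$ sends $P_{z,w}$ to $P_{z+k,w-k}$. For $k\ne0$ these two measures are
mutually singular, by Theorem \ref{disjoint}. Hence there is a set $Y$ of full
$P_{z,w}$-measure such that $S^kY\cap Y=\varnothing$ for all $k\ne0$. By
Proposition \ref{gamma}, we may assume that $\gamma^\pm=0$ on $Y$.

Let $\om_1,\om_2\in Y$ with $X(\om_1)=X(\om_2)$. A zero $\eta\in(-1,0)$
contributes to $F_\om$ either the factor $(\zeta-\eta)/\zeta$ or the factor
$(\zeta-\eta)/(\zeta+1)$. These differ by the factor $u=1+1/\zeta$. The choice
is the same for $\om_1$ and $\om_2$ for all but finitely many zeros, because
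$\beta_i^\pm\to0$. The finitely many coordinates $\beta_i^\pm=1$ contribute a
power of $u$. So $\om_2=S^k\om_1$ for some $k$, which forces $k=0$. \qed

\end{document}
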